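\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
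\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Shortwave instability and blowup]{Shortwave instability and the lifespan of ideal fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Growth of the shortwave cocycle of a three-dimensional ideal fluid is
proved to force blowup. We give an explicit condition on one solution of
the bicharacteristic-amplitude system under which a smooth perturbation
of size $\e$ becomes singular before a prescribed time. Size is measured
in a norm that controls local existence. As a consequence, near any steady
flow on the torus with unstable essential spectrum, the shortest lifespan
of perturbations of size $\e$ is exactly of order $\log(1/\e)$.
\end{abstract}

\maketitle

\section{Introduction}

The essential spectrum of the linearized Euler equation is governed by a
finite-dimensional cocycle, which describes short waves carried by a fluid
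particle. This theory goes back to Friedlander and Vishik \cite{FV,V} and
Lifschitz and Hameiri \cite{LH}, and was related to the dynamical spectrum
and Ma\~n\'e sequences by Shvydkoy \cite{S1,S2}. What the essential spectrum
means for the nonlinear equation has been much less clear. The classical
theorems that pass from linear to nonlinear instability need an eigenvalue
or a spectral gap \cite{FSV,BGS,Lin,LZ}, and in three dimensions the
essential spectrum has no gaps \cite{S3}.

In this paper we show that an unstable essential spectrum always leads to
a singularity, and does so on the time scale of the linear theory. This
follows from a blowup criterion, valid for any smooth solution, which
involves only the linear cocycle along one trajectory.

\section{Statements of the results}\label{S:state}

We consider the Euler equation on $\T^3=\mathbb{R}^3/2\pi\mathbb{Z}^3$,
\begin{equation}\label{E}
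u_t+(u\cdot\n)u+\n\mathsf p=0,\qquad \dv u=0 .
\end{equation}
All initial data are smooth and divergence-free, and $T^*(u_0)$ is the
lifespan of the smooth solution. If it is finite, then the vorticity
becomes unbounded \cite{BKM}. Perturbations are measured in the norm
$$
\|v\|=\sum_{k\in\mathbb{Z}^3}(1+|k|)\,|\hat v(k)| .
$$
It dominates the norms of $C^1$ and of $B^1_{\infty,1}$, and \eqref{E} is
locally well-posed in the latter space \cite{PP}. So a small perturbation
cannot produce a singularity quickly. It has to be amplified first. Our
goal is to estimate the shortest lifespan
$$
\cT(u_0,\e)=\inf\{T^*(u_0+v):\ \|v\|\le\e\}.
$$

\begin{definition}
Let $A(t)$ be a trace-free $3\times3$ matrix function. A \emph{wave} over
$A$ is a solution, with $\xi,b\ne0$, of the bicharacteristic-amplitude
system
\begin{equation}\label{BAS}
\dot\xi=-A^\top\xi,\qquad
\dot b=-Ab+2\,\frac{\xi\cdot Ab}{|\xi|^2}\,\xi,\qquad b\perp\xi .
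\end{equation}
Its \emph{amplitude} is $h=|\xi||b|$. If $A$ is the matrix $\p u$ evaluated
on a particle trajectory, we speak of a wave along that particle.
\end{definition}

Thus $h$ is the size of the vorticity of the WKB disturbance with velocity
$b$ and frequency $\xi$. Our main result is the following.

\begin{theorem}\label{T:main}
There is an absolute constant $C_*$ with the following property. Let $u$
be a smooth solution of \eqref{E} on $[0,T]$, and let $h$, with $h(0)=1$, be
the amplitude of a wave along the particle issuing from $a_0$. Suppose that
for some $\e>0$ and $L\ge2$,
\begin{equation}\label{crit}
\frac{\e^2}{\e+|\curl u(0,a_0)|}\int_0^T\min\{h(t),L\}\,dt>C_*\log^2L .
\end{equation}
Then there is a smooth $v$ with $\|v\|\le\e$ such that $T^*(u(0)+v)\le T$.
Until it blows up, the perturbed velocity stays within $\e$ of $u$ in the
uniform norm.
\end{theorem}

Vasseur and Vishik \cite{VV} showed that blowup forces unbounded growth of
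the solutions of \eqref{BAS}. Theorem \ref{T:main} goes in the opposite
direction.

Now let $u_0$ be a smooth steady flow, and let $\mathbf G_t$ be the group
generated by the linearized equation. Put
$$
\mu_m=\lim_{t\to\infty}t^{-1}\log\sup|\xi(t)|^m|b(t)|,
$$
where the supremum is over all particles and all waves with
$|\xi(0)|=|b(0)|=1$. This is the top of the dynamical spectrum of the cocycle
$\mathbf{BX}^m$ of \cite{S2}. By \cite{V,S1}, the essential spectral radius
of $\mathbf G_t$ on $H^m$ equals $e^{t\mu_m}$ for $t>0$.

\begin{theorem}\label{T:steady}
Suppose that the essential spectral radius of $\mathbf G_1$ on $L^2$, or on
some $H^m$, exceeds $1$. Then $\mu_1>0$, and there is $c=c(u_0)>0$ such that
$$
c\log\frac1\e\ \le\ \cT(u_0,\e)\ \le\ \frac{2+o(1)}{\mu_1}\,\log\frac1\e
\qquad\text{as }\e\to0 .
$$
If $u_0$ has a nondegenerate stagnation point, and $\la_0$ is the largest
eigenvalue of $\p u_0$ there, then also
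$\cT(u_0,\e)\le(\la_0^{-1}+o(1))\log(1/\e)$.
\end{theorem}

Nothing is assumed about the discrete spectrum. The theorem covers every
steady flow with exponential stretching of trajectories, and every flow
with an elliptic or centrifugal shortwave instability. For the ABC flow with
$A=B=C=1$ one can take $\la_0=\sqrt2$. Without exponential growth the
criterion still gives a polynomial bound.

\begin{corollary}\label{C:all}
For every smooth datum $u_0$, steady or not, and every $\e>0$,
$$
\cT(u_0,\e)\le C\e^{-1}+C\e^{-2}\min_{\T^3}|\curl u_0|
$$
with an absolute constant $C$. For $u_0=0$ the order $\e^{-1}$ is optimal.
\end{corollary}

These statements may be compared with the theorem of Koch \cite{K} on
nonlinear instability of plane flows in $C^{1,\alpha}$. Our conclusion is
much stronger, but our perturbations, although smooth, are small only in a
scale-invariant norm. We do not prove smallness in $C^{1,\alpha}$ or in
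$H^s$, $s>5/2$, and we do not know if the constant $2$ in Theorem
\ref{T:steady} is optimal.

Singular solutions of \eqref{E} in the whole space were found in the class
$C^{1,\alpha}$ by Elgindi \cite{El} and, through a cascade of vortex layers,
by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Smooth data that blow up
were constructed on $\mathbb R^3$ by OpenAI \cite{OAI} (see also \cite{Z}),
and on $\T^3$ by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. In such
constructions one is free to design the flow from the start. Here the flow
is given, it is followed for a long time, and nothing is known about it
except \eqref{crit}.

The proof has three parts. Section \ref{S:chains} contains the main new
argument. It shows that finitely many small waves, each riding on the
previous ones, steer the velocity gradient along the particle into a very
strong shear of a special shape. That waves can be superposed in this way on
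a linear flow is classical \cite{CC,FH}. Section \ref{S:real} realizes such
waves by exact solutions. Section \ref{S:cascade} continues the shear by an
infinite cascade. The mechanism of the last two sections is that of
\cite{OAI}. From there we take the model equation \eqref{model} and the way
it reproduces the shear, the one-sided bound on the pressure Hessian with
its two-point problem, the asymmetric wave profile, and the use of Gevrey
expansions. We give full proofs because we need these on the torus, without
symmetry, and after an arbitrary history.

Below $C$ and $c$ denote positive absolute constants, and
$(b\otimes\xi)z=(\xi\cdot z)b$.

\section{Chains of waves}\label{S:chains}

A \emph{path} is a trace-free matrix function $A(t)$ for which
$H=-\dot A-A^2$ is symmetric. Solutions of $\dot d=Ad$ are called
\emph{material vectors}, and $F$ is their fundamental matrix, $F(0)=I$. The
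vorticity $\om$, defined by $(A-A^\top)z=\om\times z$, is a material vector.
The gradient of an Euler flow along a particle is a path, with
$H=\p^2\mathsf p$.

For a wave over $A$ put
$$
p=\xi/|\xi|,\quad q=b/|b|,\quad \ka=p\cdot Aq,\quad \beta=(p\times q)\cdot Aq .
$$
If $A$ is a path, then $\om\cdot\xi$ is constant, and \eqref{BAS} gives
\begin{equation}\label{vort}
\frac d{dt}(\xi\times b)=A(\xi\times b)+(\om\cdot\xi)\,b .
\end{equation}
In particular $|\dot h|\le|A|h$. A direct computation shows that
$A'=A+b\otimes\xi$ is again a path, and with $Y=\int_0^tF^{-1}b$,
\begin{equation}\label{add}
\om'=\om+\xi\times b,\quad H'=H-2h\ka\,p\otimes p,\quad
F'=F(I+Y\otimes\xi(0)).
\end{equation}

Let us fix $u$, $a_0$ and $\e$ as in Theorem \ref{T:main}. Since \eqref{crit}
is strict, we may decrease $T$ and assume that $u$ is defined slightly
beyond $T$. Let $M_0\ge T+1$ bound $|\p u|$ and $|\p^2\mathsf p|$
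everywhere. A \emph{chain} is a finite sequence of waves added one after
another, as in \eqref{add}, to the path of $u$ along $a_0$. Its \emph{cost} is
$\sum h_i(0)$, and its \emph{weight} is $\fm(t)=M_0+\sum h_i(t)$. The resulting
path satisfies
$$
|A|\le\fm,\qquad|\dot A|\le3\fm^2,\qquad|\dot\fm|\le\fm^2 .
$$

We use two kinds of waves. Given a material vector $d\ne0$, choose a
solution $\xi$ of the first equation in \eqref{BAS} orthogonal to $d$ and
$\om$. By \eqref{vort}, $b=d\times\xi/|\xi|^2$ defines a wave with
$\xi\times b=d$ and $h=|d|$. We call it the \emph{frozen} wave with vorticity
$d$.

If $\om\neq0$, the frozen wave with vorticity $-s\om$ is called a
\emph{planar} wave of strength $s$. For it
$b\otimes\xi=-s(\om\times p)\otimes p$. Its \emph{crest}, the line spanned by
$\om\times p$, moves as the projection of a material line onto $\om^\perp$,
and may be prescribed at any one moment. The vector $\om$ remains material
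after the wave is added. When several planar waves are added in a row, their
strengths all refer to this original $\om$.

Let $G(t):\om(0)^\perp\to\om(t)^\perp$ be the projection of $F(t)$,
multiplied by $(|\om(t)|/|\om(0)|)^{1/2}$. It preserves area, and
$|G|\le|F|^{3/2}$. A planar wave whose initial crest is spanned by a unit
vector $z$ changes $G$ into
\begin{equation}\label{G}
G'=G\Big(I\pm z\otimes z^\perp\int_0^t\frac{s|\om|}{|Gz|^2}\,dt'\Big).
\end{equation}
The first lemma says that planar waves produce stretching over any path.

\begin{lemma}\label{L:planar}
Let $0\le w\le|\om|$ be measurable on $[0,T]$, let $0<s\le1/2$, and let
$r\ge1$ be an integer with $s\int w\ge Cr^2$. Then one can add at most $r$
planar waves, each of strength $s/r$, so that $|F|\ge4^r$ on a set $E$ with
$\int_Ew\ge2^{-r-1}\int w$.
\end{lemma}

\begin{proof}
It suffices to obtain $|G|\ge8^r$ on $E$. Let $t^*$ divide the mass of
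$w\,dt$ in half. We start with $E=[t^*,T]$, where $|G|\ge1$. We will find a
wave that multiplies $|G|$ by at least $8$ on a subset carrying half of the
mass of $E$, and repeat this $r$ times.

If at some stage $|G|\ge8^r$ on a set carrying a quarter of the total mass,
we are done. Otherwise $|G|\le8^r$ on a subset of $[0,t^*]$ carrying a
quarter of it. Put
$$
y(z)=\frac sr\int_0^{t^*}\frac{|\om|}{|Gz|^2}\,dt ,
$$
and let $z_1$ maximize $y$ on the unit circle. For $t$ in the above subset
the function $|Gz|^{-2}$ has mean $1$ and is at most $64^r$. So at least half
of its integral comes from the arcs $|\det(z,z_1)|\ge64^{-r}/10$. The
integral of $|\det(z,z_1)|^{-1}$ over these arcs is at most $Cr$. Hence there
is $z_2$ with
$$
y(z_2)\,|\det(z_1,z_2)|\ge c\,s\,r^{-2}\int w\ge18 .
$$
Since $|Gz_1|+|Gz_2|\ge|G||\det(z_1,z_2)|$, at every $t\ge t^*$ we have
$y(z_i)|Gz_i|\ge9|G|$ for $i=1$ or $i=2$. For that crest \eqref{G} gives
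$|G'|\ge8|G|$. One of the two crests serves half of the mass of $E$.
\end{proof}

\begin{definition}
Let $k\ge20$. A chain is a \emph{shear of type $(M,k)$} at time $t_1$ if its
last wave is frozen, the chain of the other waves has weight at most $M$ on
$[0,t_1]$, and the last amplitude satisfies $h(t_1)=M^k$ and $h\le2M^k$ on
$[0,t_1]$. The shear is \emph{sudden} if there is $t_0\le t_1$ such that
$h\le M^3$ on $[0,t_0]$ and $h\ge M^2$ on $[t_0,t_1]$.
\end{definition}

These upper bounds persist, up to a factor $C$, until the time
$t_1+1/(2M)$.

\begin{lemma}\label{L:tower}
If $C_*$ is large enough, then for arbitrarily large $M$ there are shears of
type $(M,20)$, at times $t_1\le T$, of cost at most $5\e$.
\end{lemma}

\begin{proof}
Let $\om_0=\curl u(0,a_0)$, $\bar\e=\e^2/(\e+|\om_0|)$ and $\e_j=2^{-j}\e$.
We construct an increasing sequence of chains, starting from the empty one.
Over the $j$-th chain we are given a wave with $h(0)=1$ and a number $L_j$,
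and we put $I_j=\int_0^T\min\{h,L_j\}$. For $j=0$ these come from
\eqref{crit}.

Add $\pm\e_j$ times this wave. For one choice of the sign the new vorticity
satisfies $|\om|\ge\e_jh$ on a set carrying half of $I_j$. Let
$w=\e_j\min\{h,L_j\}$ on this set and $w=0$ elsewhere. Apply Lemma
\ref{L:planar} with
$$
s=\frac{\e_j}{|\om_0|+4\e},\qquad r_j=\big\lfloor c\,2^{-j}\sqrt{\bar\e I_j}\big\rfloor .
$$
This defines the next chain. The step costs at most $2\e_j$, so all the
chains cost at most $4\e$.

The new matrix $F_{j+1}$ has norm at least $4^{r_j}$ on a set of length at
least $2^{-r_j-2}I_j/L_j$. On a third of this set one of its columns has
length at least $4^{r_j}/2$. We continue with the frozen wave of that column
and with $L_{j+1}=4^{r_j}$. Then $I_{j+1}\ge2^{r_j}I_j/(24L_j)$. If $C_*$ is
large, then $r_0$ is large and $2^{r_0/2}\ge24L_0$. By induction,
$$
2^{r_j/2}\ge24L_j,\qquad I_{j+1}\ge2^{r_j/2}I_j,\qquad r_{j+1}\ge2^{r_j/4}.
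$$

Let $R_j$ be the maximum of $|F_i(t)|$ over $i\le j$ and $t\le T$. It grows
faster than any double exponential, so $R_{j+1}>R_j^{30}$ for infinitely
many $j$. The waves added at step $i\ge1$ have total amplitude at most
$2\e_iR_i$. Hence the $(j+1)$-st chain has weight at most $M=C'R_j$, with $C'$
independent of $j$. For large $j$ as above there is a frozen wave over this
chain, of cost at most $1/M$, whose maximal amplitude on $[0,T]$ is $M^{20}$.
We add it and let $t_1$ be the time of the maximum.
\end{proof}

In the rest of this section all chains have cost at most $6\e$, and $M$ is
sufficiently large, depending on $u$, $\e$ and the exponents involved.

Consider a shear of type $(M,k)$, with path $A=B+b\otimes\xi$ and vorticity
$\om$. Put $\Om=|\om|=h+O(M)$ and introduce the frame
$$
e_1=\xi/|\xi|,\qquad e_3=\om/\Om,\qquad e_2=e_3\times e_1 .
$$
Since $\xi\perp\om$, we have $\dot\om=B\om$. So the frame turns with speed
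$O(M)$, $|\dot\Om|\le CM\Om$, and $A=\Om\,e_2\otimes e_1+O(M)$. We write
$$
\dot e_3=\alpha e_1+\gamma e_2,\qquad \alpha=e_1\cdot Be_3,\quad\gamma=e_2\cdot Be_3 .
$$
Let us add planar waves of strengths $s_j$ with crests
$\sin\vt_j\,e_1+\cos\vt_j\,e_2$. The components of a material vector of the
new path obey
\begin{equation}\label{comp}
\begin{aligned}
\dot d_1&=(O(M)-\sigma)d_1+\Om f\,d_2,\\
\dot d_2&=\tilde\Om\,d_1+(O(M)+\sigma)d_2,\\
\dot d_3&=2\alpha d_1+2\gamma d_2+O(M)d_3,
\end{aligned}
\end{equation}
where $f=\sum s_j\sin^2\vt_j$, $\sigma=\Om\sum s_j\sin\vt_j\cos\vt_j$, and
$\tilde\Om=\Om(1-\sum s_j\cos^2\vt_j)+O(M)$. Here we used that $\xi\cdot d$ is
conserved by $A$, that $\om$ is material, and that $A^\top e_3=Ae_3$. In
the coordinates $(d_1,d_2)=\rho(\sin\vt,\cos\vt)$,
\begin{align}
\dot\vt&=-\Om\sin^2\vt+\Om\sum s_j\sin^2(\vt-\vt_j)+O(M|\sin\vt|),\label{angle}\\
\dot\rho/\rho&=\tfrac12\Om\sin2\vt-\tfrac12\Om\sum s_j\sin2(\vt-\vt_j)+O(M).\label{rho}
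\end{align}
Each $\vt_j$ solves \eqref{angle} with the sum taken over the earlier waves.

A wave inserted to act at time $t_1$ is present from the beginning, and may
act earlier in an uncontrolled way. Suddenness is what prevents this.

\begin{lemma}\label{L:sudden}
Let $k\ge20$. A shear of type $(M,20)$ at time $t_1$ extends, at an additional
cost $o(1)$ as $M\to\infty$, to a sudden shear of type $(M^{21},k)$ at a time
$t_2\le t_1$.
\end{lemma}

\begin{proof}
Since $|\dot h|\le Mh$, we have $\int_0^{t_1}\Om\ge cM^{19}$. Apply Lemma
\ref{L:planar} on $[0,t_1]$ with $w=\Om$, $s=1/M$ and $r=\lceil M^5\rceil$.
The new chain has weight at most $M_1=M^{21}$. The function
$e^{-M^3t}|F(t)|$ attains its maximum over $[0,t_1]$ at some $t_2>0$. So there
is a material vector with
$$
|d(t_2)|=M_1^k,\qquad|d(t)|\le e^{-M^3(t_2-t)}|d(t_2)|\quad(t\le t_2).
$$
Its growth rate at $t_2$ is at least $M^3$. Hence $\Om\ge cM^3$ on
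$J=[t_2-M^{-2},t_2]$. This interval lies to the right of $0$, because
$\Om(0)$ is bounded. Before $J$ we have $|d|\le1/M$.

Let $t_0\in J$ be the last time at which $|d|=M_1^2$. On $J$ we have
$\tilde\Om\ge\Om/2$, $0\le f\le1$ and $\sigma^2\le\Om^2f$. With
$D=\tilde\Om d_1^2+\Om fd_2^2$, the system \eqref{comp} gives
$$
\frac d{dt}(d_1d_2)=D+O(M)\,d_1d_2,\qquad|\dot d|\le C\sqrt{\Om D}+CM|d| .
$$
By the first relation the integral of $D$ over $J\cap[0,t_0]$ is at most
$CM_1^4$. By the second, $|d|\le CM_1^{5/2}\le M_1^3$ on that interval. It
remains to add the frozen wave with vorticity $d$.
\end{proof}

The next lemma turns a sudden shear into a much stronger one, whose shape we
can adjust. We write $\ka^-=\max\{-\ka,0\}$.

\begin{lemma}\label{L:transfer}
There is an absolute constant $k_0\ge20$ with the following property.
Consider a sudden shear of type $(M,k_0)$ at time $t_1$. Put $h=M^{k_0}$ and
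$\la=h^{-1/4}$, and let $l\ge20$. There are times $t_1<t_2<t_3\le t_1+h^{-2/3}$,
with $t_3-t_2\ge1/(2h)$, and a family of extensions of the chain depending
continuously on $s\in[-\la,0]$. Each has additional cost $o(1)$ and is a
sudden shear of type $(h^2,l)$ at time $t_2$. Its last wave has amplitude at
most $1$ on $[0,t_1]$, and its other waves have weight at most $Ch$ on
$[0,t_3]$. Moreover:
\begin{itemize}
\item[(a)] For $s=-\la$ the new shear has $|\alpha(t_2)|\ge2$.
\item[(b)] Suppose the given shear has $\alpha(t_1)\ge1$ and
$\gamma(t_1)\ge-\la^2$. Then the last wave has $\ka\ge1/2$ on $[t_1,t_3]$. Its
values $\beta(t_2)$ for $s=0$ and $s=-\la$ have opposite signs and moduli at
least $\la/2$. Finally, summing over all waves of the extended chain,
\begin{equation}\label{hardy0}
\int_{t_1}^{t_3}(t_3-t)\Big(M_0+2\sum h_i\ka_i^-\Big)dt\le\frac14 .
\end{equation}
\end{itemize}
\end{lemma}

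\begin{proof}
In this proof $\lesssim$ and $O_M$ allow a factor $M^C$, with $C$ independent
of $k_0$. In particular $\log(1/\la)\lesssim1$. We take $k_0$ so large that
each such factor is less than $\la^{-1/10}$.

Let $\tau=\int_{t_1}^t\Om$ and $\tau_*=\lceil M^6/\la\rceil$. Let $t_2$ and
$t_3$ correspond to $\tau_*$ and $\tau_*+1$. On $[t_1,t_3]$ the quantities
$\Om/h$, $\alpha$ and $\gamma$ stay within $\la^2$ of $1$, $\alpha(t_1)$ and
$\gamma(t_1)$. Primes denote derivatives in $\tau$.

For $j=1,\dots,\tau_*$ add a planar wave of strength $s_j=\la^2/\pi$ with
$\vt_j=\pi/2$ at $\tau=j$. Then add one more, of strength $s$, whose angle
$\vt_*$ equals $\pi/2$ at $\tau=\tau_*$. The sum of the moduli of the
strengths is $\lesssim\la$. Denote the resulting path by $\hat A$.

\emph{Step 1: the crests.} Every crest is moved only by waves of positive
strength. So on $[t_0,t_3]$ the right side of its equation \eqref{angle} is
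nonnegative at $0$ and $\pi$, and negative at $\pi/2$. Hence its angle lies in
$(\pi/2,\pi)$ before the prescribed moment and in $(0,\pi/2)$ after it.

Put $f_0=\sum_{j\le\tau_*}s_j\sin^2\vt_j$. For $0\le\tau\le\tau_*+1$ every
crest satisfies
$$
\vt'=-(1+O_M(\la))\sin^2\vt+g,\qquad|g|\le2f_0+CM/h .
$$
Thus $\int\sin^2\vt_j\le C+4\int f_0$. Multiplying by $s_j$ and summing, we get
$\int f_0\lesssim\la$, and so $\int|g|\lesssim\la$. Comparison with the equation
$\vt'=-c\vt^2$, forward from $\tau=j$ and likewise backward for $\pi-\vt$,
gives
\begin{equation}\label{crest}
\sin\vt_j\lesssim(1+|\tau-j|)^{-1},\qquad\sin\vt_*\lesssim(1+|\tau-\tau_*|)^{-1}.
\end{equation}
Also, $\int_0^\tau\sin^2\vt_j=\vt_j(0)-\vt_j(\tau)+O_M(\la)$, and the same
holds for $\vt_*$. With $\phi=s\int_0^\tau\sin^2\vt_*$ we conclude that
\begin{gather*}
f_0\lesssim\la^2,\qquad\int_0^\tau f_0=\la^2\tau+O_M(\la^2),\\
|\phi|\le4\la,\qquad\int_0^{\tau_*+1}|\phi|\lesssim\la,\qquad
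\phi(\tau_*)=\frac{\pi s}2+O_M(\la^2).
\end{gather*}

\emph{Step 2: a growing vector.} Let $d$ be the material vector of $\hat A$
with $\vt=\la$, $\rho=1$ and $d_3=0$ at $\tau=0$. Put
$\bar\vt=\vt-\phi-\int_0^\tau(f_0-\la^2)$. As long as $|\vt|\le10\la$,
\eqref{angle} and Step 1 show that $\bar\vt'=\la^2-\bar\vt^2$ up to a term whose
$L^1$ norm is $O_M(\la^2)$. The equilibrium $\la$ is attracting. So on the
whole interval, using also \eqref{rho},
\begin{equation}\label{grow}
\vt=\la+\phi+O_M(\la^2),\qquad\rho=e^{\la\tau}(1+O_M(\la)).
\end{equation}
From now on $\alpha$ and $\gamma$ denote the values at $t_1$. Put
$g_0=\alpha\la+\gamma$. The last equation in \eqref{comp} yields
\begin{equation}\label{Delta}
\Delta:=\frac{hd_3}\rho=\frac{2g_0}\la(1-e^{-\la\tau})+O_M(\la+|\gamma|).
\end{equation}
In particular $|\Delta|\lesssim1/\la$ and $|d_3|/\rho\lesssim\la^3$.

\emph{Step 3: its past.} On $[t_0,t_1]$ let $\Theta$ be the largest of the
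angles $\pi-\vt_j$ and $\pi-\vt_*$. Then $\Theta(t_1)\ge c$, and by
\eqref{angle}, almost everywhere,
$$
c\,\Om\Theta^2-CM\Theta\le\dot\Theta\le C\Om\Theta^2+CM\Theta .
$$
The upper bound gives $1/\Theta\le e^{CM^2}$, and then the lower bound gives
$\int\Om\Theta\,dt\le CM^2$. In the variables $(d_1/\Theta,d_2,d_3)$ the
coefficients of \eqref{comp} are $O(\Om\Theta+M)$. On $[0,t_0]$ we simply have
$|\hat A|\le CM^3$. Therefore $|d|\le e^{M^5}$ on $[0,t_1]$, whereas
$|d(t_2)|\ge e^{M^6}/2$.

As the last wave we add the frozen wave whose vorticity is the negative
multiple of $d$ with length $h^{2l}$ at $t_2$. Its amplitude is at most $e^{-M}$
on $[0,t_1]$, and is proportional to $e^{\la\tau}(1+o(1))$ afterwards. So we
have a sudden shear of type $(h^2,l)$.

\emph{Step 4: its shape.} Let $m=\sin\vt\,e_1+\cos\vt\,e_2$. For the last wave,
$p=\cos\vt\,e_1-\sin\vt\,e_2$, and $q$ is the direction of $e_3-(\Delta/h)m$.
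We have
$$
\hat Ae_3=\hat A^\top e_3=\alpha e_1+\gamma e_2+O(M)e_3+O(\la^2).
$$
The numbers $p\cdot\hat Am$ and $m\cdot\hat Am$ equal the right sides of
\eqref{angle} and \eqref{rho}, up to $O(M)$. Hence
$$
p\cdot\hat Am=h\big(s\sin^2\vt_*+O_M(\la^2)\big),\qquad
m\cdot\hat Am\big|_{t_2}=h\big(\vt+O_M(\la^2)\big).
$$
At $t_2$ the new vorticity has direction $-m+O_M(\la^3)$. So for $s=-\la$ the
new value of $|\alpha|$ is $h\la(1+o(1))$. This proves (a).

In case (b) we have $g_0\ge\la-\la^2$ and $\la+|\gamma|\le2g_0$. Since $s\le0$,
\eqref{Delta} gives
$$
\ka=\alpha-s\Delta\sin^2\vt_*+O_M(\la)\ge\alpha-O_M(\la)\ge\tfrac12 .
$$
Next, $p\times q=-d/|d|$, so at $t_2$
$$
-\beta=\gamma+\alpha\vt-\Delta\vt+o(g_0)=\gamma+\alpha\vt-2g_0\vt/\la+o(g_0).
$$
For $s=0$ we have $\vt=\la+O_M(\la^2)$, and this equals $-g_0(1+o(1))$. For
$s=-\la$ we have $\vt=(1-\frac\pi2)\la+O_M(\la^2)$, and it is at least
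$(\frac\pi2-1-o(1))g_0$.

It remains to prove \eqref{hardy0}. The last wave contributes nothing. The
constant $M_0$ and the old waves contribute at most $CMh\cdot h^{-4/3}$. For
each added planar wave, as in \eqref{angle},
$$
h_j\ka_j=s_j\Om^2\big((1+O_M(\la))\sin^2\vt_j+O_M(\la^2)\big).
$$
So the sum of their negative parts is $\lesssim h^2(\la^3+\la\sin^2\vt_*)$. By
\eqref{crest} its contribution is $\lesssim\la$.
\end{proof}

\section{Realization of a wave}\label{S:real}

We describe a solution on $[0,T]$ by its flow $X(t,a)$, with $X(0,a)=a$. Put
$F=\n X$, $A=\dot FF^{-1}$ and $H=-\ddot FF^{-1}$. Equation \eqref{E} says that
$\det F=1$ and that $F^\top\ddot X$ is a gradient. The solution has
\emph{size} at most $P$, where $P\ge2$, if $T\le P$ and
$$
|\p_t^i\p_a^\nu F|\le P^{1+|\nu|}\,|\nu|!^2\qquad\text{for }i\le2\text{ and all }\nu .
$$
Let $\PP$ be the Leray projection onto the divergence-free fields
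$L^2_\sigma$, and let $\QQ=I-\PP$. For a field $y$, with $Z=Fy$, define
$$
\cL y=F^\top(\ddot Z+HZ)=F^\top(F\ddot y+2\dot F\dot y).
$$

\begin{lemma}\label{L:real}
Let $X$ have size at most $P$, and let $(\xi,b)$ be a wave over
$A(\cdot,a_0)$ with $|\xi(0)|=1$. Suppose that
\begin{itemize}
\item[(i)] $|b(t')|\le P|b(t)|\le P^2$ for $t'\le t$;
\item[(ii)] on some closed translation-invariant subspace $\cY$ of
$C^2([0,T];L^2_\sigma)$, whose elements vanish at $t=0$, the operator
$\PP\cL:\cY\to C([0,T];L^2_\sigma)$ has an inverse of norm at most $P$.
\end{itemize}
Then for every $N\ge P^C$ there are a solution $X'$ on $[0,T]$ of size at most
$N^4$ and a function $0\le\phi(a)\le1$, with $\phi(a_0)=1$, such that everywhere
\begin{equation}\label{real1}
|A'-A-\phi\,b\otimes\xi|+|H'-H+2\phi\,h\ka\,p\otimes p|\le1/P
\end{equation}
and $|u'-u|\le1/P$. At $a_0$ the formula for $F'$ in \eqref{add} holds up to an
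error $1/P$. The increment $v=u'(0)-u(0)$ satisfies, for $m\ge1$,
\begin{equation}\label{real2}
\|v\|\le Ch(0)+1/P,\qquad\|v\|_{H^m}\le C_m\big(P^{Cm}/N+N^{2m}h(0)\big).
\end{equation}
\end{lemma}

For any solution of finite size and any wave, the hypotheses hold for all
large $P$: let $\cY$ consist of the fields with zero Cauchy data.

In the proof we associate with a basic norm $|\cdot|$ the Gevrey norm
$$
|f|_\rho=\sum_{k\ge0}\frac{\rho^k}{k!^2}\max_{|\nu|=k}|\p^\nu f| .
$$
The same definition applies to operators, with derivatives understood as
commutators. We use three elementary facts.
\begin{itemize}
\item[(G1)] Bounded multilinear maps obeying the Leibniz rule keep their
bounds in these norms.
\item[(G2)] $|\p f|_{\rho'}\le C\rho(\rho-\rho')^{-2}|f|_\rho$ for $\rho'<\rho$.
\item[(G3)] If $|S|_\rho\le Q$ and $|S^{-1}|\le Q$, then
$|S^{-1}|_{\rho/(2Q^2)}\le2Q$.
\end{itemize}
The last one follows from the Leibniz rule applied to $SS^{-1}=I$. We norm
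$H^3$ by $\sum_{|\nu|\le3}\rho^{|\nu|}\|\p^\nu f\|_{L^2}$. Then, by (G1) and
(G2), an operator on $L^2$ with $|S|_{2\rho}\le Q$ has norm at most $CQ$ on the
Gevrey space of radius $\rho$ based on $H^3$.

\begin{proof}[Proof of Lemma \ref{L:real}]
\emph{Step 1: the equations.} Put
$$
\mathcal M(Z)=\int_0^1\big(\adj(F+s\n Z)-\adj F\big)Z\,ds .
$$
By Piola's identity, $\det(F+\n Z)-\det F=\dv((\adj F)Z+\mathcal M(Z))$. Also,
$(\n Z)^\top\ddot X$ equals $-\ddot F^\top Z$ modulo gradients. Call a pair of
fields \emph{trivial} if the first is a gradient and the second is
divergence-free. Then $X+Z$, with $Z=Fy$, is a solution exactly when
$$
\mathcal F(y)=\big(\cL y+(\n Z)^\top\ddot Z,\ y+\mathcal M(Z)\big)
$$
is trivial. A \emph{residual} of $y$ is any pair that differs from
$\mathcal F(y)$ by a trivial one.

Let $\xi_0=\xi(0)$. We first look for a profile $y(t,a,\theta)$, periodic in
$\theta$, to be evaluated at $\theta=N\xi_0\cdot(a-a_0)$. So $\n$ is replaced
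by $\n_N=\n_a+N\xi_0\p_\theta$, and
$$
\mathcal F(y)=(\cL y,y)+N\cB(y,y)+\mathcal C(y),
$$
where
$$
\cB(y,y')=\Big((\p_\theta Z\cdot\ddot Z')\,\xi_0,\
\tfrac12\big(\adj(F+\p_\theta Z\otimes\xi_0)-\adj F\big)Z'\Big).
$$
The adjugate is affine in rank-one directions. Hence $\cB$ is bilinear, and
$\mathcal C$ consists of quadratic terms free of $N$ and of cubic terms with at
most one factor $N$. The first component of $\cB$ is parallel to $\xi_0$, and
the second is orthogonal to $\xi_0$.

\emph{Step 2: a parametrix.} Let $\Pi$ be the projection onto $\xi_0^\perp$,
and let $W(t)=|b(t)|/P\le1$. For fixed $a$ and $y\perp\xi_0$, the equation
$\Pi\cL y=0$ says that $(F^{-\top}\xi_0,F\dot y)$ solves \eqref{BAS}. At $a_0$
every solution with the given $\xi$ has the form
$$
c_1(t)\,b+c_2\,\frac{\xi\times b}{h^2},\qquad \dot c_2=0,\quad
|\dot c_1|\le\frac{2|A||c_2|}{h|b|}.
$$
By (i), the propagator from $t'$ to $t\ge t'$ has norm at most
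$P^CW(t)/W(t')$. So the solution $y\perp\xi_0$ of $\Pi\cL y=r$ with zero Cauchy
data obeys
$$
|y|+|\dot y|+|\ddot y|\le P^CW\sup_t(|r|/W).
$$
By a Neumann series the same holds on the ball $|a-a_0|\le\ell=P^{-C_2}$, if
$C_2$ is large, both pointwise and for $L^2$ norms in $(a,\theta)$. On this ball
let $Y\perp\xi_0$ solve $\Pi\cL Y=0$ with $Y(0)=0$ and $\dot Y(0)=b(0)$.

Write a profile as $\bar f+\tilde f$, where $\bar f$ is the mean in $\theta$. We
require $\tilde f$ to be supported in the ball, and use the basic norm
$$
\sup_t\|\bar f\|_{H^3}+\sup_tW^{-1}\|\tilde f\|_{H^3}.
$$
For $y$ and for the second component of a residual we include two time
derivatives, and require vanishing at $t=0$. Gevrey norms are taken in
$(a,\theta)$, with radii between $\rho/2$ and $\rho=P^{-C}$. Products are then
bounded with constant $P^C$.

Given $r=(r_1,r_2)$, define $z=\cS r$ by
$$
\bar z-\bar r_2\in\cY,\quad\PP\cL\bar z=\PP\bar r_1;\qquad
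\xi_0\cdot\tilde z=\xi_0\cdot\tilde r_2,\quad\Pi\cL\tilde z=\Pi\tilde r_1,
$$
with zero Cauchy data for $\Pi\tilde z$. By (ii), the estimate above and (G3),
$\cS$ has norm at most $P^C$. The mean of $r-(\cL z,z)$ is trivial. Its
oscillating part has the form $(g\xi_0,k)$ with $k\perp\xi_0$. This differs
from the trivial pair
$$
N^{-1}\big(\n_N\p_\theta^{-1}g,\ \n_N\times\p_\theta^{-1}(k\times\xi_0)\big)
$$
by $N^{-1}$ times terms containing one derivative in $a$.

\emph{Step 3: iteration.} Let $\chi$ be a fixed Gevrey-2 cutoff rescaled to the
ball, with $0\le\chi\le1$ and $\chi(a_0)=1$. Let $n=\lceil1/\ell\rceil$ and
$$
\psi(\theta)=\frac2n\sum_{k=1}^n\Big(1-\frac k{n+1}\Big)\frac{\sin k\theta}k .
$$
Then $\psi'$ is a convex combination of cosines, $\psi'(0)=1$, and
$\psi'\ge-\ell$ because the Fej\'er kernel is nonnegative. We start from
$y^0=N^{-1}\chi\psi Y$ and $r^0=\mathcal F(y^0)$, and put
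$y^{j+1}=y^j-\cS r^j$. By Step 2, $y^{j+1}$ has a residual
$$
r^{j+1}=(\cK_j+N^{-1}\mathcal E_j)r^j,\qquad
\cK_jr=-N\cB(y^j,\cS r)-N\cB(\cS r,y^{j+1}).
$$
The linear operator $N^{-1}\mathcal E_j$ accounts for the error of the
parametrix and for the increment of $\mathcal C$. We make
$J=\lfloor N^{1/1000}\rfloor$ steps, and decrease the radius by $\rho/(2J)$ at
each. As long as $|y^j|\le P^C/N$, the operators $\cK_j$ and $\mathcal E_j$ have
norms at most $P^CJ^4\le N^{1/100}/2$.

Let $V_1$ be the space of pairs with $\tilde r_1\parallel\xi_0$ and
$\tilde r_2\perp\xi_0$, and let $V_2$ consist of the pairs in $V_1$ with mean
zero. The range of $\cK_j$ lies in $V_1$. If $r\in V_1$, then $\cS r$ does not
depend on $\theta$, so $\cK_jr\in V_2$. If $r\in V_2$, then $\cS r=0$. Thus a
product of any three of the $\cK_j$ vanishes.

Furthermore, $r^0\in V_2+O(P^CN^{-2})$, because $\Pi\cL Y=0$ and both $\psi$ and
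$\psi\psi'$ have mean zero. By induction,
$$
|r^j|\le N^{(j+1)/100}\,N^{-2-\lfloor(j-1)/3\rfloor},\qquad1\le j\le J .
$$
This preserves the assumption on $y^j$, and gives
\begin{equation}\label{iter}
|y^J-y^0|_{\rho/2}\le N^{-1.9},\qquad|r^J|_{\rho/2}\le N^{-J/4}.
\end{equation}

\emph{Step 4: the exact solution.} Now substitute
$\theta=N\xi_0\cdot(a-a_0)$. Let $\hat X=X+Fy^J$ and $\hat F=\n\hat X$. With
two time derivatives, $\hat F$ has Gevrey norm at most $P^C$, based on
$L^\infty$, at radius $N^{-2}$. The map $X'=\hat X+Z$ is a solution if
\begin{align*}
\PP\big(\hat F^\top\ddot Z-(\p_t^2\hat F)^\top Z\big)&=-\PP\big(r_1^J+(\n Z)^\top\ddot Z\big),\\
\QQ\big((\adj\hat F)Z\big)&=-\QQ\big(r_2^J+\hat{\mathcal M}(Z)\big),
\end{align*}
where $\hat{\mathcal M}$ is formed with $\hat F$. We solve this system with
$Z(0)=0$, in the space of $C^2$ functions of $t$ with values in the Gevrey space
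of radius $N^{-3}$ based on $H^3$.

Suppose the right sides are given, and let $y=(\adj\hat F)Z$. The second
equation determines $\QQ y$. The first is then a linear second order ordinary
differential equation for $\PP y$, with leading coefficient $\PP g\PP$, where
$g=\hat F^\top\hat F/\det\hat F\ge P^{-C}$. By (G3), after inverting this
operator all the coefficients have norm at most $P^C$. So the solution operator,
with zero Cauchy data for $\PP y$, has norm at most $\exp(P^C)$.

The nonlinear terms lose no derivative, because
\begin{align*}
\curl\big((\n Z)^\top\ddot Z\big)&=\sum_k\n\ddot Z_k\times\n Z_k,\\
\dv\hat{\mathcal M}(Z)&=\tr(\hat F\adj\n Z)+\det\n Z,
\end{align*}
and $H^2$ is an algebra. By (G1) they are multilinear maps of norm at most
$N^C$. If $N$ is a large enough power of $P$, then \eqref{iter} and the
contraction principle give a solution $Z$ of norm at most $N^{-J/8}$. The
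maps $X'(t)$ are volume-preserving local diffeomorphisms homotopic to the
identity. So they form the flow of an Euler solution, of size at most $N^4$.

\emph{Step 5: the estimates.} By \eqref{iter}, with two time derivatives,
$X'-X=O(P^C/N)$ and
$$
F'=F(I+\chi\psi'\,Y\otimes\xi_0)+O(N^{-4/5}).
$$
So at each label $a$ the formulas \eqref{add} hold up to $P^CN^{-4/5}$, for the
wave $(F^{-\top}\xi_0,\chi\psi'F\dot Y)$. Replacing this wave by
$(\xi,\phi b)$, where $\phi=\max\{\chi\psi',0\}$, makes an error $P^C\ell$, with
$C$ independent of $C_2$. This proves \eqref{real1} and the statements on $u'$
and $F'$.

Finally, $v=\dot y^J(0)+\dot Z(0)$. The $H^m$ bound follows from \eqref{iter},
since the oscillating part carries the factor $W(0)\le h(0)$. The leading term
$\dot y^0(0)$ is a convex combination of the fields
$(kN)^{-1}\chi\sin(k\theta)\,b(0)$. Each has $\|\cdot\|$-norm at most $Ch(0)$,
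because $|\hat\chi(\eta)|\le C\ell^3(1+\ell|\eta|)^{-5}$. For $g$ supported in
the ball we have $\|ge^{ik\theta}\|\le C|k|N\|g\|_{H^3}$, with the usual
$H^3$ norm and $k\ne0$. So the remaining terms contribute at most
$P^CN^{-0.9}$.
\end{proof}

\section{The cascade}\label{S:cascade}

We fix a large absolute constant $k_1$, to be determined in the proof of Lemma
\ref{L:amp}.

\begin{definition}
A solution of finite size on $[0,T]$ is \emph{primed at level $x$} if there are
$T_0\le t_1<T$ and $M\ge1$ with the following properties.
\begin{itemize}
\item[(P1)] On $[t_1,T]$ one has $A(t,a_0)=B+b\otimes\xi+E$, where $(\xi,b)$ is a
wave over $B$. With $h$, $\ka$, $\beta$ evaluated at $t_1$,
\begin{gather*}
|B|+|\dot B|\le M,\quad|E|+|\dot E|\le1/h,\quad T=t_1+2x^3/\sqrt{h\ka},\\
\ka\ge1/M,\quad|\beta|=\ka/x^2,\quad h\ge(Mx)^{k_1}.
\end{gather*}
\item[(P2)] The quantities $T$, $h$, $|F(t,a_0)|$ and $|A(t,a_0)|$ are at most
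$e^{\sqrt x}$, and $\int_0^{T_0}\sup_a|A|\,dt\le\sqrt x$.
\item[(P3)] On $[T_0,T]$ one has $H(t,a)\le K(t)I$ for all $a$, where $K\ge0$ and
$\int_{T_0}^T(T-t)K\,dt\le\frac12-\frac1x$.
\end{itemize}
\end{definition}

We call a quantity \emph{moderate} if it is at most $e^{C\sqrt x}$, and use the
time $\tau=\sqrt{h\ka}\,(t-t_1)$.

\begin{lemma}\label{L:amp}
Let a solution be primed at a sufficiently large level $x$. Let $t_*$ and
$t_1'$ correspond to $\tau=x/2$ and $\tau=x^3$. There is a wave over
$A(\cdot,a_0)$ on $[0,T]$ whose parameters $h'$, $\ka'$, $\beta'$ satisfy:
\begin{itemize}
\item[(a)] $h'(t')/h'(t)$ is moderate for $t'\le t$;
\item[(b)] $h'\le e^{-x/10}h'(t_1')$ on $[0,t_*]$, and $\ka'>0$ on $[t_*,T]$;
\item[(c)] at $t_1'$ one has $\ka'\ge\ka/2$ and $|\beta'|=\ka'/x'^2$, with
$x^2/2\le x'\le2x^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the frame $e_1=p$, $e_2=q$, $e_3=\pm p\times q$ of the wave in (P1). The
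sign is chosen so that $e_3\cdot Bq$, which we now call $\beta$, is positive at
$t_1$. Let $\dot\zeta=-A^\top\zeta$ and $\zeta(t_1)=e_3$. By (P2),
$|\zeta|^{\pm1}$ is moderate. We consider waves $(\zeta,w)$ over $A$.

\emph{Step 1: choice of the wave.} By \eqref{vort} and \eqref{BAS}, the vector
$d=\zeta\times w$ satisfies $\ddot d+Hd\parallel\zeta$. Since $d\perp\zeta$, we
get $\frac{d^2}{dt^2}|d|\ge-K|d|$ on $[T_0,T]$. The Green function of any
subinterval $[t',t'']$ is at most $T-t$. So (P3) gives
\begin{equation}\label{max}
\max_{[t',t'']}|d|\le2\max\{|d(t')|,|d(t'')|\}.
\end{equation}
On $[0,T_0]$ the length $|d|$ changes by a moderate factor. For two waves
$\det(\zeta,w_1,w_2)$ is constant, so $|d_1\times d_2|/|\zeta|$ is constant.

Hence there is a solution $d^-$ with $|d^-(0)|=1$ and $|d^-(T)|$ moderate. By
\eqref{max} it is moderate on all of $[0,T]$. Let $d^+(0)$ be a unit vector in
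$\zeta(0)^\perp$ orthogonal to $d^-(0)$. Then $1/|d^+|$ is moderate on $[0,T]$,
and \eqref{max} gives (a) for the corresponding wave $w^+$. This is our wave.

\emph{Step 2: the model.} By \eqref{BAS} we have $\dot e_2=\ka e_1-\beta e_3$,
and the whole frame turns with speed $O(M)$. With
$\Lambda=2\,\zeta\cdot Aw/|\zeta|^2$, and with the current values of $h$, $\ka$,
$\beta$, the equations on $[t_1,T]$ read
\begin{gather*}
\dot\zeta_1=-h\zeta_2+O(M|\zeta|),\qquad\dot\zeta_3=O(M|\zeta|),\\
\dot\zeta_2=-2\beta\zeta_3+O(M|\zeta_2|+|\zeta|/h),\\
\dot w_1=-2\ka w_2+\Lambda\zeta_1+O(M|w_1|+M|w_3|+|w|/h),\\
\dot w_2=-hw_1+\Lambda\zeta_2+O(M|w|).
\end{gather*}
Let $\eta$ denote any quantity bounded by $(Mx)^Ch^{-1/2}$, with $C$ independent
of $k_1$. We choose $k_1$ so that all those occurring below are less than
$(Mx)^{-10}$. On $[t_1,T]$ the relative variation of $h$, $\ka$ and $\beta$ is
$O(\eta)$.

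Put $\delta=\sqrt{\ka/h}$ and $\sigma=x^{-2}$, and write
$\zeta=(R,\delta Q,S)$ and $w=(\delta U,V,\delta U_3)$. Up to $O(\eta)$,
$$
S=1,\qquad Q=-2\sigma\tau,\qquad R=\sigma\tau^2 .
$$
Up to errors $O(\eta)$ in the coefficients, the constraint $w\perp\zeta$ gives
$U_3=-RU-QV$, and
\begin{gather*}
\zeta\cdot Aw=\ka\big(QU+(R+\sigma)V\big),\\
V_\tau=-U,\qquad U_\tau=-2V+\frac{2R\,(QU+(R+\sigma)V)}{1+R^2}.
\end{gather*}
Without the errors this system is equivalent to
\begin{equation}\label{model}
\big((1+\sigma^2\tau^4)V_\tau\big)_\tau=2(1-\sigma^2\tau^2)V .
\end{equation}

Let $V$ solve \eqref{model} with $V(0)=1$ and $V_\tau(0)=0$. The function
$g=(1+\sigma^2\tau^4)V_\tau/V$ obeys
$$
g_\tau=2(1-\sigma^2\tau^2)-\frac{g^2}{1+\sigma^2\tau^4}.
$$
So $\tanh\tau\le g\le2$ on $[0,x]$, and $V_\tau/V\ge1/3$ on $[1,x]$.

For $\tau\ge x$ substitute $z=x^2/\tau$ and $V=z\tilde V(z)$. This leaves
\eqref{model} unchanged. Therefore
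$\tilde g=-(1+\sigma^2z^4)\tilde V_z/\tilde V$ obeys
$$
-\tilde g_z=2(1-\sigma^2z^2)-\frac{\tilde g^2}{1+\sigma^2z^4},\qquad
\tilde g(x)=g(x)+\frac2x .
$$
Hence $0\le\tilde g\le3$ for $0<z\le x$. For $z\le\sqrt x$ the right side is
$2-\tilde g^2+o(1)$ as $x\to\infty$. So $\tilde g=\sqrt2+o(1)$ for $z\le1$.

Put $r=\tau V_\tau/V$. For $\tau\ge x$ we have
$1+r=z\tilde g/(1+\sigma^2z^4)$. Thus for all $\tau$ we have $V>0$,
$|V_\tau|\le CV$ and $r\ge-1$. In particular $V(\tau')\le2x^2V(\tau)$ for
$\tau'\le\tau\le2x^3$. By reduction of order, the propagator of the model from
$\tau'$ to $\tau$ has norm at most $x^CV(\tau)/V(\tau')$. By Duhamel's formula
there is an exact wave $w^\circ$ whose first two rescaled components are
$(-V_\tau,V)+O(\eta V)$.

For this wave, up to $O(\eta V^2)$ and up to sign,
$$
\det(\zeta,w^\circ,Aw^\circ)=\ka\big(U(U-RU_3)+(\sigma R-1)V^2\big).
$$
So its parameters are, up to $O(\eta)$,
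$$
\ka^\circ=\ka\,\frac{R+\sigma(1+2r)}{\sqrt{1+R^2}},\qquad
\pm\beta^\circ=\ka\,\frac{\sigma R(1+r)^2-1+r^2/\tau^2}{\sqrt{1+R^2}} .
$$
For $\tau\ge x/2$ we get $\ka^\circ\ge\ka/5$. At $\tau=x^3$ we have $R=x^4$ and
$\sigma R(1+r)^2=2+o(1)$. There $\ka^\circ=\ka(1+o(1))$ and
$|\beta^\circ|=\ka x^{-4}(1+o(1))$.

\emph{Step 3: comparison.} By (a) and the constancy of
$\det(\zeta,w^+,w^\circ)$, the sine of the angle between $w^+$ and $w^\circ$ is
at most a moderate multiple of $1/V$. This is less than $e^{-x/7}$ for
$\tau\ge x/2$. We choose the sign of $w^+$ so that the angle itself is small.
Now $|A|$, $M$ and $T$ are moderate. So on $[t_*,T]$ the two waves have the same
parameters $\ka$ and $\beta$, and the same logarithmic growth, up to $e^{-x/8}$.
Since $V(x)\ge e^{x/6}V(x/2)$, properties (b) and (c) follow from (a) and Step 2.
\end{proof}

\begin{lemma}\label{L:blow}
Let $u$ be a solution on $[0,T]$ primed at a sufficiently large level $x$. Then
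there is a smooth $v$ with $\|v\|\le2/x$ and $T^*(u(0)+v)\le T$. Until it blows
up, the perturbed velocity stays within $2/x$ of $u$.
\end{lemma}

Note that no relation between $x$ and the size of $u$ is required.

\begin{proof}
Take the wave of Lemma \ref{L:amp}. Normalize it so that its initial covector
has length $1$ and $h'(t_1')=h^{4k_1}$. Put $M'=h^2$ and
$T'=t_1'+2x'^3/\sqrt{h'\ka'}$, with $h'$ and $\ka'$ evaluated at $t_1'$. Then
$T'\le T$, the amplitude $h'$ is moderate on $[0,T']$, and $h'\le e^{-x/11}$ on
$[0,t_*]$. If $u$ has size at most $P_0$, we apply Lemma \ref{L:real} on
$[0,T']$ with
$$
P=\max\{P_0,e^{\sqrt x}\}^C,\qquad\log N=x^{1/4}\log P .
$$

Hypothesis (i) follows from Lemma \ref{L:amp}(a). For (ii), let $\cY$ be defined
by $y(0)=0$ and $y(T_0)=y(T')$. If $y$ vanishes at $T_0$ and $T'$, then
$|Z(t)|^2\le(T'-t)\int_{T_0}^{T'}|\dot Z|^2$. So by (P3), integrating over
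$[T_0,T']\times\T^3$,
$$
-\iint\cL y\cdot y=\iint\big(|\dot Z|^2-HZ\cdot Z\big)\ge\frac12\iint|\dot Z|^2 .
$$
The Lax--Milgram lemma solves $\PP\cL y=r$ uniquely with these boundary
conditions. Since $\PP F^\top F\PP\ge P_0^{-C}$, the equation then gives
$\|y\|_{C^2L^2}\le P_0^C\|r\|_{CL^2}$. Continue $y$ backward to $t=0$. By the
energy estimate for $F\dot y$ and by (P2), this costs a factor
$P_0^Ce^{\sqrt x}$. Finally subtract $y(0)$, which does not change $\cL y$. This
proves (ii).

The new solution is primed at level $x'$, with the same $T_0$. Indeed, (P1)
holds with $B=A(\cdot,a_0)$, by Lemma \ref{L:amp}(c), \eqref{real1}, and the
identity $\dot A=-H-A^2$. In (P2) the integral increases by less than $1$, and
the other quantities are moderate, hence at most $e^{\sqrt{x'}}$. In (P3) we
increase $K$ by $2h'\ka'^-+1/P$. By Lemma \ref{L:amp}(b), this adds less than
$1/(2x)$ to the integral. The changes of the datum in $\|\cdot\|$, and of the
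velocity in the uniform norm, are at most $1/x$.

We iterate, and obtain solutions $u_j$ on decreasing intervals $[0,T_j]$, with
levels $x_{j+1}\ge x_j^2/2$. Let $\pi_j$ be the value of
$\max\{1,x^{-1/2}\log P_0\}$ at step $j$. The next size is at most $N^4$, so
$$
\pi_{j+1}\le\max\{1,Cx_j^{-1/4}\pi_j\}.
$$
Thus $\pi_j=1$ after finitely many steps. From then on $\log N\le Cx^{3/4}$. By
\eqref{real2}, the increments of the data are bounded in $H^m$ by
$$
C_m\big(P^{Cm-x^{1/4}}+\exp(Cmx^{3/4}-x/11)\big),
$$
which is summable for every $m$. So $u_j(0)$ converges in $C^\infty$ to some
$u(0)+v$, with $\|v\|\le2/x$.

Suppose the lifespan of this datum exceeds some $T_i$. By continuous dependence
in $H^4$, the gradients of the $u_j$ are bounded uniformly in $j$. But they reach
$h_j/2\to\infty$, a contradiction. Before the blowup time the solution is the
limit of the $u_j$, which gives the last assertion.
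\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
It suffices to obtain the bounds with $C\e$ in place of $\e$, since this
constant can be absorbed into $C_*$. Condition \eqref{crit} is open, so we may
replace $u(0)$ by a nearby trigonometric polynomial. The solution then stays
analytic on the whole time interval \cite{BB,KV}, and so does its flow. In
particular it has finite size.

Lemmas \ref{L:tower} and \ref{L:sudden} give sudden shears of type $(M,k_0)$
with $M$ arbitrarily large. By Lemma \ref{L:transfer}(a) with $l=k_0$, we may
assume in addition that $|\alpha(t_1)|\ge2$. Changing the sign of $b$ in the last
wave sends $(\alpha,\gamma)$ to $(-\alpha,\gamma)+O(M^2/h)$. Changing the signs
of both $\xi$ and $b$ sends it to $(-\alpha,-\gamma)$. So we can arrange the
hypothesis of Lemma \ref{L:transfer}(b).

Apply that lemma with $l=4k_1$. Since $1/2\le\ka\le Ch$, there is $s$ for which
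the last wave has $|\beta|=\ka h^{-8}$ at $t_2$. For large $M$ the whole chain
costs at most $6\e$, and $t_3$ is less than the original $T$.

We realize the waves of this chain one at a time on $[0,t_3]$ by Lemma
\ref{L:real}, keeping their initial data. The parameter $P$ may be taken
arbitrarily large at each step, and solutions of \eqref{BAS} depend continuously
on the path. So we obtain a solution of finite size whose datum is within $C\e$
of $u(0)$, and which has the following properties up to arbitrarily small errors.
Its velocity is $u$. Its path along $a_0$, together with the time derivative, is
that of the chain. At every label,
$$
|A|\le M_0+\sum h_i,\qquad H\le\Big(M_0+2\sum h_i\ka_i^-\Big)I .
$$

Restricted to a suitable interval, this solution is primed at a level $x$ close
to $h^4$. In the definition we take $t_1$, $t_2$ and $h^3$ for $T_0$, $t_1$ and
$M$. The last amplitude is close to $h^{8k_1}$, so (P1) holds, and the interval in
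(P1) ends before $t_3$. The chain has weight $O(h)$ on $[0,t_1]$, and also on
$[0,t_3]$ if the last wave is omitted. With \eqref{add} this gives
$$
\int_0^{t_1}\sup_a|A|\,dt\le CMh,\qquad|F(t,a_0)|\le e^{CMh}.
$$
So (P2) holds, as $\sqrt x$ is close to $h^2$. Finally, (P3) follows from
\eqref{hardy0}. Lemma \ref{L:blow} completes the proof.
\end{proof}

\section{Lifespan near a given flow}\label{S:steady}

We return to the consequences stated in Section \ref{S:state}. The lower bounds
rest on the standard transport, product and pressure estimates in
$B=B^1_{\infty,1}$; see \cite{PP} and \cite[Chapters 3 and 7]{BCD}. For the
difference $v$ between a smooth solution and a steady flow $u_0$ they give
\begin{equation}\label{apriori}
\|v(t)\|_B\le C\|v(0)\|+C\int_0^t\big(\|u_0\|_{C^3}+\|v\|_B\big)\|v\|_B\,dt' .
\end{equation}
By \cite{BKM} the solution stays smooth as long as $\|v\|_B$ is bounded. Hence
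$\cT(u_0,\e)\ge c(u_0)\log(1/\e)$ for small $\e$, and $\cT(0,\e)\ge c/\e$.

\begin{proof}[Proof of Theorem \ref{T:steady}]
By assumption $\mu_m>0$ for some $m$. Suppose that $\mu_1\le0$. The length of any
material vector is the amplitude of a frozen wave, so $|F|\le e^{o(t)}$
uniformly. Since $\det F=1$, also $|F^{-1}|\le e^{o(t)}$. Then
$|\xi(t)|=e^{o(t)}$ uniformly, and all the $\mu_m$ coincide, a contradiction.
Thus $\mu_1>0$.

The supremum of $h(t)/h(0)$ over all waves is submultiplicative in $t$, so it is
at least $e^{\mu_1t}$. For $T\ge1$ choose a wave with $h(0)=1$ and
$h(T)\ge e^{\mu_1T}/2$. Since $|\dot h|\le|\p u_0|h$, we have $h\le L=e^{C'T}$ and
$\int_0^Th\ge c'e^{\mu_1T}$, with constants depending on $u_0$. So \eqref{crit}
holds as soon as $\e^2e^{\mu_1T}\ge C''T^2$. This gives the upper bound. The lower
bound was derived from \eqref{apriori}.

At a nondegenerate stagnation point the steady vorticity equation reads
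$(\p u_0)\om=0$, so $\om=0$. Then $\p u_0$ is symmetric and trace-free, and
$\la_0>0$. The frozen wave of the top eigenvector has $h=e^{\la_0t}$. Now
\eqref{crit} holds as soon as $\e e^{\la_0T}\ge C''T^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:all}]
Let $T$ be the stated bound. We may assume that the solution with datum $u_0$ is
smooth on $[0,T]$. Let $a_0$ minimize $|\curl u_0|$. Since $\det F=1$, one of the
columns of $F(t,a_0)$ has length at least $1$ on a set of times of measure at
least $T/3$. Its frozen wave satisfies \eqref{crit} with $L=2$, if $C$ is large
enough. Optimality for $u_0=0$ follows from \eqref{apriori}.
\end{proof}

\end{document}
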